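\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stable Euler flows with many concentrated vortices]{Stable plane Euler flows with arbitrarily many concentrated vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Lyapunov stable sets of steady solutions of the Euler equation in a bounded planar domain with any number of concentrated vortices, of any signs, near any strict local minimum point of the Kirchhoff--Routh function. Stability was previously known for one vortex and for two vortices of opposite signs. The obstacle in all other cases is that vortices of the same sign can exchange vorticity. We show that the exchange costs energy in both directions when the weaker vortex has a sufficiently small core. If $\kappa_i$ are the circulations and $\ep_i$ the core sizes, the condition is $\ep_i^{|\kappa_i|}\ll\ep_j^{|\kappa_j|}$ whenever $0<\kappa_i/\kappa_j<1$. Up to a constant factor, it is also necessary for a concentrated flow to be a local energy maximizer. Under a slightly stronger condition, unsteady vortices trapped in a well of the Kirchhoff--Routh function stay concentrated for all time, and on the sphere two vortices of the same sign and of arbitrary shapes never merge.
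\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^2$ be a smooth, bounded, simply-connected domain. The vorticity of an ideal fluid that fills $D$ and does not cross $\partial D$ obeys the Euler equation
\begin{equation}\label{euler}
\partial_t\omega+\nabla^\perp\cG\omega\cdot\nabla\omega=0,
\end{equation}
where $\cG$ is the inverse of $-\Delta$ with zero Dirichlet data and $\nabla^\perp=(\partial_2,-\partial_1)$. Bounded initial vorticity gives a unique global solution \cite{Y}. If $\omega$ consists of $k$ small blobs with circulations $\kappa_1,\dots,\kappa_k$, their positions approximately solve the \emph{point vortex system}
\begin{equation}\label{pv}
\kappa_i\frac{dY_i}{dt}=-\nabla_{i}^\perp W(Y_1,\dots,Y_k),\qquad i=1,\dots,k,
\end{equation}
where $W$ is the Kirchhoff--Routh function, defined in \eqref{kr} below. Since $W$ is conserved by \eqref{pv}, its strict local minimum points are stable equilibria. This paper asks whether their stability survives in the Euler equation.

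Steady Euler flows near point vortex equilibria have been constructed by maximizing the kinetic energy \cite{T83,EM} and by solving semilinear elliptic problems \cite{SV,CPY}. Long, Wang and Zeng \cite{LWZ} gave a perturbative construction and studied linear stability. Nonlinear stability rests on Burton's theorem \cite{B05} that a strict local maximizer of the energy on a class of rearrangements is stable. By this route Cao and Wang \cite{CW19,CW21} treated concentrated patches, and Wang \cite{W} treated general profiles. Wang and Zuo \cite{WZ} obtained stable sign-changing flows in every such domain, without assuming that $W$ has an isolated minimum point. Recently Cao and Wang \cite{CW26} proved that nearly radial vortices, not necessarily close to a steady flow, persist for all time near a strict local minimum point of $W$.

Each of these nonlinear stability results concerns one vortex, or two vortices of opposite signs. The case of more than two vortices is stated as an open question in \cite{W}, and the difficulty caused by equal signs is also discussed in \cite{CW26}. For several vortices of the same sign, the results we know of are of three kinds.
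\begin{itemize}
\item[(i)] Blobs of size $\ep$ stay concentrated for times of order $|\ln\ep|$ \cite{MP,BM}. For nearly circular blobs, Meyer \cite{M} reaches times of order $\ep^{-1}|\ln\ep|^{-1/2}$.
\item[(ii)] Control for all time is available under symmetry assumptions, or when the vortices move apart; see \cite{Z,CJY,AJY}.
\item[(iii)] Particular global solutions have been constructed, for instance in \cite{DPMP,HHM}.
\end{itemize}
The difficulty is that moving vorticity from one vortex to another of the same sign can \emph{raise} the energy. The conservation laws then do not prevent a slow merger.

Our purpose is to show that this difficulty disappears for suitable core sizes, and to determine these sizes. Consider positive vortices with circulations $\kappa_1<\kappa_2$ and core sizes $\ep_1,\ep_2$, and put $L_i=\ln(1/\ep_i)$. To leading order, removing a small circulation $m$ from vortex $i$ costs the energy $\frac{m}{2\pi}\kappa_iL_i$. Neither the removed fluid nor the other vortex can be compressed, so placing this fluid on vortex $j$ returns only $\frac{m}{2\pi}\kappa_j\min\{L_1,L_2\}$. Transfer from the stronger vortex to the weaker one therefore loses energy. Transfer in the other direction gains energy if $\ep_1=\ep_2$, but it loses energy as well if
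\begin{equation}\label{heur}
\kappa_1L_1>\kappa_2L_2.
\end{equation}
This holds, for example, when the two vortices have the same leading self-energy $\kappa_i^2L_i/4\pi$.

We turn this observation into the following results, which need no symmetry. Under a condition of type \eqref{heur}, every well of $W$ carries a stable set of steady flows, for any $k$, any signs, any distinct circulations and any bounded profiles (Theorem \ref{steady}). The condition is sharp for local energy maximizers (Theorem \ref{nec}). In particular, with a common core size there are no concentrated local maximizers beyond the two cases known before. Unsteady vortices in a well stay concentrated for all time (Theorem \ref{dyn}). On the sphere, two vortices keep their distance for all time (Theorem \ref{sphere}).

The computation above fails for extremely small $m$. A tiny amount of fluid from the stronger vortex does gain energy by settling around the weaker one. For this reason we cannot confine each blob to its own disc, as is done in \cite{EM,W}. We constrain the stream function instead, and let the maximizer distribute this fluid.

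Section 2 contains the statements and Section 3 some preliminary lemmas. Stable steady flows are constructed in Section 4, and the necessity of the condition is proved in Section 5. Section 6 deals with unsteady flows. Section 7 gives examples of wells.

\section{Main results}

We write the Green function of $D$ and the kinetic energy as
\[
G(x,y)=\frac1{2\pi}\ln\frac1{|x-y|}-h(x,y),\qquad E(v)=\frac12\int_Dv\,\cG v\,dx .
\]
The Robin function is $H(x)=h(x,x)$. Fix nonzero numbers $\kappa_1,\dots,\kappa_k$ and put
\[
\gamma_i=|\kappa_i|,\qquad\sigma_i=\operatorname{sgn}\kappa_i,\qquad
i\prec j\ \Longleftrightarrow\ \sigma_i=\sigma_j\text{ and }\gamma_i<\gamma_j .
\]
On $\mathbb D^k=\{X\in D^k\mid X_i\ne X_j\text{ for }i\neq j\}$ the Kirchhoff--Routh function is
\begin{equation}\label{kr}
W(X)=-\sum_{i<j}\kappa_i\kappa_jG(X_i,X_j)+\frac12\sum_i\kappa_i^2H(X_i).
\end{equation}
A \emph{well} is a nonempty open set $\cO$ with compact closure in $\mathbb D^k$ such that
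\[
w_0:=\min_{\overline\cO}W<w_\partial:=\min_{\partial\cO}W .
\]
Small balls around a strict local minimum point are wells. The minimum points in a well need not be isolated.

The Lebesgue measure of a set $U$ is denoted by $|U|$, and $\|\cdot\|_p$ is the norm of $L^p(D)$. The rearrangement class of $v$ consists of all $u$ on $D$ with $|\{u>s\}|=|\{v>s\}|$ for every $s\in\R$. Solutions of \eqref{euler} are understood in Yudovich's sense. They conserve $E$ and are transported by a measure-preserving flow. Any bounded function transported by this flow stays in its rearrangement class and depends continuously on $t$ in $L^p(D)$ for $p<\infty$; see \cite{B05}. As in \cite{W,WZ}, a set $\cM\subset L^\infty(D)$ is \emph{Lyapunov stable in $L^p$} if for every $\alpha>0$ there is $\beta>0$ such that all solutions satisfy
\[
\dist_{L^p}(\omega(0),\cM)<\beta\quad\Longrightarrow\quad\sup_{t\in\R}\dist_{L^p}(\omega(t),\cM)<\alpha .
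\]

Fix $K\ge\pi$. For $\ep=(\ep_1,\dots,\ep_k)\in(0,1)^k$ set
\[
|\ep|=\max_i\ep_i,\qquad L_i=\ln(1/\ep_i),\qquad L=\min_iL_i .
\]
An \emph{$\ep$-system} is a $k$-tuple $f=(f_1,\dots,f_k)$ of measurable functions on $D$ with
\begin{equation}\label{system}
0\le f_i\le K\ep_i^{-2},\quad \int_Df_i\,dx=\gamma_i,\quad|\{f_i>0\}|\le K\ep_i^2,\quad f_if_j=0\ \ (i\ne j).
\end{equation}
Its vorticity is $v_f=\sum_i\sigma_if_i$. We measure concentration by
\[
J_i(g,z)=\int_D\ln^+\frac{|y-z|}{\ep_i}\,g(y)\,dy .
\]
If $J_i(f_i,z)\le C$, then the mass of $f_i$ outside $B_{R\ep_i}(z)$ is at most $C/\ln R$ for every $R>1$.

We use two forms of \eqref{heur}, with parameters $\delta,\theta>0$:
\begin{itemize}
\item[(H1)] $\ep_i^{\gamma_i}\le\delta\,\ep_j^{\gamma_j}$ whenever $i\prec j$;
\item[(H2)] $\ep_i^{\gamma_i}\le\ep_j^{(1+\theta)\gamma_j}$ whenever $i\prec j$.
\end{itemize}
For small $|\ep|$, (H2) implies (H1). The choice $\ep_i=\epsilon^{1/\kappa_i^2}$, $0<\epsilon<1$, satisfies (H2) with a $\theta$ that depends only on the circulations. No relation is imposed between vortices of opposite signs. Below, $o(1)$ denotes a quantity that tends to zero with $|\ep|$, uniformly over all systems considered.

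Our first result concerns steady flows.

\begin{theorem}\label{steady}
Let $\kappa_1,\dots,\kappa_k$ be distinct and let $\cO$ be a well. There are $\delta,\bar\ep,C>0$ with the following property. Suppose that $|\ep|<\bar\ep$, that {\rm(H1)} holds, and that $\cR$ is the rearrangement class of the vorticity of an $\ep$-system. Then there is a nonempty set $\cM\subset\cR$ such that, for every $1<p<\infty$:
\begin{itemize}
\item[(i)] {\rm(Maximality)} $\cM$ is compact in $L^p(D)$. The energy is constant on $\cM$ and strictly smaller on the rest of a neighborhood of $\cM$ in $\cR$.
\item[(ii)] {\rm(Steadiness)} Each $\zeta\in\cM$ is a steady solution of \eqref{euler}, and $\zeta=\phi(\cG\zeta)$ a.e.\ for some nondecreasing $\phi$.
\item[(iii)] {\rm(Stability)} $\cM$ is Lyapunov stable in $L^p$.
\item[(iv)] {\rm(Size and location)} For each $\zeta\in\cM$ there is $X\in\cO$, with $W(X)=w_0+o(1)$, such that $\zeta$ vanishes outside the discs
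\[
B_{Cs_i}(X_i),\qquad s_i=\max\{\ep_j^{\gamma_j/\gamma_i}\mid\sigma_j=\sigma_i\}.
\]
In the $i$-th disc $\sigma_i\zeta\ge0$, and the integral of $\zeta$ is $\kappa_i+o(1)$. Moreover $\zeta=v_f$ for an $\ep$-system $f$, with $kK$ in place of $K$, such that $J_i(f_i,X_i)\le C$ for all $i$.
\end{itemize}
\end{theorem}

In the limit the circulations need not be distinct.

\begin{corollary}\label{cor}
Let $\kappa_1,\dots,\kappa_k$ be any nonzero numbers and let $\bar X$ be a strict local minimum point of $W$. There are nonempty sets $\cM_n$ of steady solutions, compact and Lyapunov stable in $L^p$ for all $1<p<\infty$, whose elements converge as measures to $\sum_i\kappa_i\delta_{\bar X_i}$ and whose supports shrink to $\{\bar X_1,\dots,\bar X_k\}$.
\end{corollary}

For positive patches, an arbitrarily small change of the domain gives the stability of a single flow.

\begin{theorem}\label{single}
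In Theorem \ref{steady}, suppose that all $\kappa_i$ are positive and that the functions in $\cR$ take finitely many values. Let $\zeta\in\cM$. For all small $s>0$, $\zeta$ is a steady solution in the smooth simply-connected domain $D_s=\{\cG\zeta>s\}$, and $\{\zeta\}$ is Lyapunov stable in $L^p(D_s)$ for all $1<p<\infty$.
\end{theorem}

The next theorem shows that the hypotheses on $\kappa_i$ and $\ep_i$ in Theorem \ref{steady} cannot be weakened, apart from the value of $\delta$.

\begin{theorem}\label{nec}
Let $\kappa_1,\dots,\kappa_k$ be nonzero, $\Sigma\subset\mathbb D^k$ compact, $A>0$ and $1<p<\infty$. There are $\bar\ep,C>0$ with the following property. Let $|\ep|<\bar\ep$, $X\in\Sigma$, and let $f$ be an $\ep$-system with $J_i(f_i,X_i)\le A$ for all $i$. If $v_f$ is a local maximizer of $E$ on its rearrangement class in the $L^p$ topology, then $\kappa_1,\dots,\kappa_k$ are distinct and
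\[
\ep_i^{\gamma_i}\le C\ep_j^{\gamma_j}\qquad\text{whenever }i\prec j .
\]
\end{theorem}

We turn to unsteady flows. For a bounded, compactly supported $g\ge0$ with symmetric-decreasing rearrangement $g^*$, put
\[
Ng(x)=\frac1{2\pi}\int\ln\frac1{|x-y|}\,g(y)\,dy,\qquad P(g)=\frac12\int gNg\,dx,\qquad\cD(g)=P(g^*)-P(g).
\]
The deficit $\cD(g)$ is nonnegative by Riesz's inequality \cite[\S3.7]{LL}. It is invariant under translations and mass-preserving dilations, so it depends only on the shape of the blob.

\begin{theorem}\label{dyn}
Let $\kappa_1,\dots,\kappa_k$ be distinct, $\cO$ a well, $\theta,\eta>0$ and $1<p<\infty$. There are $\bar\ep,\bar b,c,C>0$ with the following property. Suppose that $|\ep|<\bar\ep$ and that {\rm(H2)} holds. Let $X^0\in\cO$, and let $f^0$ be an $\ep$-system such that $f_i^0=0$ outside $B_{\ep_i}(X_i^0)$ and
\begin{equation}\label{trap}
\Theta:=W(X^0)+\sum_i\cD(f_i^0)\le w_\partial-\eta .
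\end{equation}
Let $b^0\in L^\infty(D)$ with $\|b^0\|_p\le\bar b$, and put $\beta=L^{-1}+\|b^0\|_p$. Let $\omega$ be the solution with initial vorticity $v_{f^0}+b^0$, and let $f_i(t)$ be $f_i^0$ transported by its flow. Then there are points $X(t)\in\cO$, with $X(0)=X^0$, such that for all $t,t_0\in\R$:
\begin{itemize}
\item[(i)] {\rm(Concentration)} $J_i(f_i(t),X_i(t))\le C$ for all $i$.
\item[(ii)] {\rm(Position and shape)} $W(X(t))+c\sum_i\cD(f_i(t))\le\Theta+C\beta$.
\item[(iii)] {\rm(Motion)} The solution $Y$ of \eqref{pv} with $Y(t_0)=X(t_0)$ satisfies
\[
|X(t)-Y(t)|\le C\beta e^{C|t-t_0|}.
\]
\end{itemize}
\end{theorem}

The admissible size $\bar b$ of the perturbation does not depend on $\ep$. By (ii), blobs with small deficits that start near a strict local minimum point of $W$ keep small deficits and stay near that point forever. This extends the qualitative conclusion of \cite{CW26} to any number of vortices. In the two cases treated there, the error term of \cite{CW26} is smaller than ours.

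On the unit sphere $\mathbb S^2\subset\R^3$, conservation of the moment $\int x\,\omega$ can take the place of the well, and no condition on the shapes is needed. We define balls, $\ep$-systems and $J_i$ using surface measure and the distance of $\R^3$.

\begin{theorem}\label{sphere}
Let $\kappa_1,\dots,\kappa_k$ be distinct, $\theta>0$ and $X^0\in(\mathbb S^2)^k$. Suppose that every $X\in(\mathbb S^2)^k$ with $\sum\kappa_iX_i=\sum\kappa_iX_i^0$ has distinct components. There are $\bar\ep,C>0$ with the following property. Suppose that $|\ep|<\bar\ep$, that {\rm(H2)} holds, and that $f^0$ is a smooth $\ep$-system with $f_i^0=0$ outside $B_{\ep_i}(X^0_i)$. Then, along the Euler flow on $\mathbb S^2$ with initial vorticity $v_{f^0}-\frac1{4\pi}\sum\kappa_i$, there are points $X(t)$ such that
\[
J_i(f_i(t),X_i(t))\le C,\qquad\Big|\sum_i\kappa_i\big(X_i(t)-X_i^0\big)\Big|\le\frac CL\qquad\text{for all }t\in\R .
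\]
If $k=2$, the hypothesis on $X^0$ holds whenever $X_1^0\ne X_2^0$, and $|X_1(t)-X_2(t)|$ differs from $|X_1^0-X_2^0|$ by at most $C/L$ for all time.
\end{theorem}

For pairs of opposite signs on the sphere, stability under odd perturbations was proved in \cite{CLW}.

Wells with many vortices do not exist in every domain. For instance, $W$ has no critical point if $D$ is convex, $k\ge2$ and all $\kappa_i$ are positive \cite{GT}. They do exist in the following situations, the first of which is the familiar dumbbell construction.

\begin{proposition}\label{wells}
{\rm(i)} For any nonzero $\kappa_1,\dots,\kappa_k$ there are domains with wells of arbitrarily large depth $w_\partial-w_0$.

{\rm(ii)} Suppose that $\kappa_i\kappa_{i+1}<0$ for $1\le i<k$ and that $\ell$ is large. Then every smooth bounded convex domain with $(-\ell,\ell)\times(-1+\ell^{-1},1-\ell^{-1})\subset D\subset\R\times(-1,1)$ has a well.
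\end{proposition}

Thus sufficiently elongated ellipses carry stable sets of steady flows with any prescribed number of vortices.

\begin{remark}
Theorem \ref{nec} excludes local maximality, not stability. Whether like-signed vortices with comparable cores can be Lyapunov stable remains open. Theorems \ref{dyn} and \ref{sphere} control the circulation and do not exclude thin filaments. We make no claim about the whole plane.
\end{remark}

\section{Preliminaries}

From now on $\Sigma\subset\mathbb D^k$ is compact, with $\Sigma=\overline\cO$ when a well is given. Fix $r\in(0,1)$ such that, for every $X\in\Sigma$, the discs $B_{4r}(X_i)$ are disjoint and contained in $D$. The letters $c,C$ denote positive constants that depend only on the data fixed at the start of the theorem being proved. In particular they do not depend on $\ep$ or $\delta$. We always take $|\ep|$ small, and we extend functions on $D$ by zero.

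By the maximum principle,
\begin{equation}\label{green}
-C\le h(x,y)\le\frac1{2\pi}\ln\frac1{|x-y|}\ \text{ on }D\times D,\qquad |h|\le C\ \text{ on }D\times B_{2r}(X_i)
\end{equation}
for $X\in\Sigma$. The quadratic form $E$ is positive definite, and
\begin{equation}\label{quad}
E(u)-E(v)=\int_D(u-v)\cG v\,dx+E(u-v).
\end{equation}

\begin{lemma}\label{pot}
Let $g\ge0$ be bounded and compactly supported, with mass $m$. For every $a>0$,
\[
2\pi Ng\le m\ln\frac1a+\frac\pi2a^2\|g\|_\infty\qquad\text{in }\R^2 .
\]
If $g=0$ outside $D$, then $0\le\cG g\le Ng+Cm$ in $D$.
\end{lemma}

\begin{proof}
Use $\ln\frac1{|x-y|}\le\ln\frac1a+\ln^+\frac a{|x-y|}$ and $\int_{\R^2}\ln^+\frac a{|y|}\,dy=\frac\pi2a^2$. The last assertion follows from \eqref{green}.
\end{proof}

The next lemma is a form of Turkington's observation that large energy forces concentration \cite{T83,T87}.

\begin{lemma}\label{conc}
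Let $f$ be an $\ep$-system and let $0\le g\le f_i$ have mass $m\ge\gamma_i/2$. There is a point $z$ with $g(z)>0$ such that
\begin{equation}\label{conc1}
mJ_i(g,z)\le m^2L_i-4\pi P(g)+C .
\end{equation}
In particular $J_i(g,z)\le C(\cD(g)+1)$.
\end{lemma}

\begin{proof}
We have
\[
\int J_i(g,z)g(z)\,dz=m^2L_i-4\pi P(g)+\iint\ln^+\frac{\ep_i}{|y-z|}\,g(y)g(z)\,dydz,
\]
and the last term is at most $\pi Km/2$. This gives \eqref{conc1}. The support of $g^*$ has diameter at most $C\ep_i$, so $4\pi P(g^*)\ge m^2L_i-C$.
\end{proof}

For $X\in\Sigma$ define the model stream function
\[
\Psi_X(x)=\sum_i\frac{\kappa_i}{2\pi}\ln\frac1{\max\{|x-X_i|,\ep_i\}} .
\]
In $B_r(X_i)$ it differs from its $i$-th term by at most $C$. In the rest of $D$ it is bounded by $C$.

\begin{lemma}\label{stream}
Let $f$ be an $\ep$-system.
\begin{itemize}
\item[(i)] If $z\in D$ and $J_i(f_i,z)\le A$, then $\int|y-z|f_i(y)\,dy\le C(A+1)/L$. Hence any two such points $z$ are at distance at most $C(A+1)/L$.
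\item[(ii)] If $X\in\Sigma$ and $J_i(f_i,X_i)\le A$ for all $i$, then $\|\cG v_f-\Psi_X\|_\infty\le C(A+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
The mass of $f_i$ outside $B_{\sqrt{\ep_i}}(z)$ is at most $2A/L_i$, which gives (i).

For (ii), fix $x\in D$ and put $z=X_i$, $R=\max\{|x-z|,\ep_i\}$. Since $|x-y|\le2R\max\{1,|y-z|/\ep_i\}$,
\[
2\pi Nf_i(x)\ge\gamma_i\ln\frac1{2R}-A .
\]
We claim that $2\pi Nf_i(x)\le\gamma_i\ln\frac1R+A+C$. If $R\le4\ep_i$, this follows from Lemma \ref{pot} with $a=\ep_i$. Otherwise let $m$ be the mass of $f_i$ outside $B_{R/2}(z)$, so that $m\ln\frac R{2\ep_i}\le A$. Applying Lemma \ref{pot} to that part of $f_i$, we get
\[
2\pi Nf_i(x)\le(\gamma_i-m)\ln\frac2R+mL_i+C\le\gamma_i\ln\frac2R+A+C .
\]
It remains to bound $Nf_i(x)-\cG f_i(x)=\int h(x,y)f_i(y)\,dy$. By \eqref{green} it is at least $-C$, and the integral over $B_r(z)$ is at most $C$. The rest of $f_i$ has mass at most $2A/L_i$. By \eqref{green} and Lemma \ref{pot}, it contributes at most $C(A+1)$.
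\end{proof}

Let $v^\Delta$ denote the nonincreasing rearrangement of $v$ on the interval $(0,|D|)$. We recall Ryff's theorem and the Hardy--Littlewood inequality.

\begin{lemma}[\cite{R,B87}]\label{ryff}
Let $v,\psi\in L^\infty(D)$. There is a measure-preserving map $\tau:D\to(0,|D|)$ with $\psi=\psi^\Delta\circ\tau$ a.e. The function $v^\Delta\circ\tau$ is a rearrangement of $v$. It maximizes $u\mapsto\int_Du\psi\,dx$ on the rearrangement class of $v$, and hence on the weak closure of this class in $L^2(D)$.
\end{lemma}

We say that $v^\Delta\circ\tau$ is \emph{ordered along} $\psi$. The last lemma is Burton's stability argument \cite{B05}; see also \cite{W}.

\begin{lemma}\label{burton}
Let $1<p<\infty$.
\begin{itemize}
\item[(i)] Let $\omega(0)=v^0+b^0$ with $v^0,b^0\in L^\infty(D)$ and $\|b^0\|_p\le1$. Let $v(t)$ be $v^0$ transported by the flow of $\omega$. Then
\[
|E(v(t))-E(v^0)|\le C(D,p)(1+\|v^0\|_1)\|b^0\|_p\qquad\text{for all }t .
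\]
\item[(ii)] Let $\cR\subset L^\infty(D)$ be a rearrangement class, and let $E=M$ on a nonempty set $\cM\subset\cR$. Suppose that for all small $\alpha>0$,
\begin{equation}\label{barrier}
\sup\{E(v)\mid v\in\cR,\ \dist_{L^p}(v,\cM)=\alpha\}<M .
\end{equation}
Then $\cM$ is Lyapunov stable in $L^p$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $b(t)=\omega(t)-v(t)$ is a rearrangement of $b^0$, so $\|\cG b(t)\|_\infty\le C(D,p)\|b^0\|_p$. Since $E(\omega)-E(v)=\int(v+b/2)\cG b\,dx$ and $E(\omega)$ is conserved, (i) follows. For (ii), take $v^0\in\cM$ and $\|b^0\|_p$ small. By (i) and \eqref{barrier}, the continuous curve $v(t)\in\cR$ never reaches distance $\alpha$ from $\cM$. Thus $\dist_{L^p}(\omega(t),\cM)\le\alpha+\|b^0\|_p$.
\end{proof}

\section{Proofs of Theorems \ref{steady} and \ref{single}}

\subsection{The variational problem}
Let $\cR$ be as in Theorem \ref{steady}, and let $F$ be the common nonincreasing rearrangement of its elements. We first split $F$ into blobs.

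\begin{lemma}\label{label}
There are disjoint intervals $I_1,\dots,I_k\subset(0,|D|)$ such that $F_i=|F|\mathbf 1_{I_i}$ satisfy
\[
F=\sum_i\sigma_iF_i\ \text{ a.e.},\qquad\int F_i=\gamma_i,\qquad F_i\le K\ep_i^{-2}.
\]
Moreover $I_i\subset(0,kK\ep_i^2)$ if $\sigma_i=1$, and $I_i\subset(|D|-kK\ep_i^2,|D|)$ if $\sigma_i=-1$.
\end{lemma}

\begin{proof}
Let $F=(v_g)^\Delta$, where $g$ is an $\ep$-system. Number the indices with $\sigma_i=1$ as $1,\dots,n$, with $\ep_1\le\dots\le\ep_n$. Define $0=t_0<\dots<t_n=|\{v_g>0\}|$ by $\int_0^{t_i}F=\gamma_1+\dots+\gamma_i$, and put $I_i=(t_{i-1},t_i)$. Let $U_i=\bigcup_{j\le i}\{g_j>0\}$, with $U_0=\varnothing$. The integral of $v_g$ over $U_i$ is $\gamma_1+\dots+\gamma_i$, so $t_i\le|U_i|\le kK\ep_i^2$. The set $\{v_g>K\ep_i^{-2}\}$ lies in $U_{i-1}$, so it carries mass at most $\gamma_1+\dots+\gamma_{i-1}$. Being a superlevel set, it therefore has measure at most $t_{i-1}$. Hence $F\le K\ep_i^{-2}$ on $I_i$. For the negative indices, apply the same argument to $-v_g$.
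\end{proof}

For any measure-preserving $\tau:D\to(0,|D|)$, the functions $F_i\circ\tau$ form an $\ep$-system with constant $kK$, whose vorticity is $F\circ\tau$. In this section we use the lemmas of Section 3 with this constant. The profiles $\rho_i=(F_i\circ\tau)^*$ do not depend on $\tau$.

Choose $\bar X\in\cO$ with $W(\bar X)=w_0$, and put $v_0=\sum_i\sigma_i\rho_i(\cdot-\bar X_i)$. Then $v_0\in\cR$ and
\begin{equation}\label{test}
E(v_0)=\sum_iP(\rho_i)-w_0+o(1).
\end{equation}
Define
\[
\lambda(v)=\min_{X\in\overline\cO}\|\cG v-\Psi_X\|_\infty .
\]
By Lemma \ref{conc} there is a constant $C_*$ such that $\cD(f_i)\le1$ implies $J_i(f_i,z)\le C_*$ for some $z\in D$. We enlarge $C_*$ so that also $J_i(\rho_i(\cdot-\bar X_i),\bar X_i)\le C_*$. Let $A_0$ be the bound given by Lemma \ref{stream}(ii) for $A=C_*$. It is independent of $\ep$ and $\delta$, and $\lambda(v_0)\le A_0$.

Let $\overline\cR$ be the weak closure of $\cR$ in $L^2(D)$, and set
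\[
\cK=\{v\in\overline\cR\mid\lambda(v)\le A_0+1\},\qquad M=\sup_\cK E,\qquad\cM=\{v\in\cK\mid E(v)=M\}.
\]
The operator $\cG:L^2(D)\to C(\overline D)$ is compact, so $E$ and $\lambda$ are weakly continuous on $\overline\cR$. Hence $\cK$ is weakly compact, $\cM$ is nonempty, and $M\ge E(v_0)$.

\subsection{The constraint is not active}

\begin{proposition}\label{interior}
Let $\delta$ and $|\ep|$ be small, and let $\zeta\in\cM$. Then $\zeta\in\cR$, $\zeta$ is ordered along $\cG\zeta$, and $\lambda(\zeta)\le A_0$. Moreover $\zeta$ satisfies assertion {\rm(iv)} of Theorem \ref{steady}.
\end{proposition}

\begin{proof}
Put $\psi=\cG\zeta$ and choose $X\in\overline\cO$ with $\|\psi-\Psi_X\|_\infty\le A_0+1$. Let $\tau$ be given by Lemma \ref{ryff}, and put $u=F\circ\tau\in\cR$ and $f_i=F_i\circ\tau$. By \eqref{quad},
\begin{equation}\label{gain}
E(u)\ge E(\zeta)+E(u-\zeta)\ge E(v_0).
\end{equation}
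We shall prove that $\lambda(u)\le A_0$. Then $u\in\cK$, and \eqref{gain} forces $u=\zeta$.

\smallskip
\noindent{\bf Step 1.} Up to a null set,
\begin{equation}\label{supp}
\{f_j>0\}\subset B_{C\ep_j}(X_j)\cup\bigcup_{i\prec j}B_{C\ep_j^{\gamma_j/\gamma_i}}(X_i).
\end{equation}
By symmetry we may assume $\sigma_j=1$. The disc with center $X_j$ and radius $\sqrt{kK}\ep_j$ has area larger than $kK\ep_j^2$, and $\psi\ge\frac{\gamma_j}{2\pi}L_j-C$ on it. Hence $\psi^\Delta\ge\frac{\gamma_j}{2\pi}L_j-C$ on $I_j$. It follows that
\[
\Psi_X(x)\ge\frac{\gamma_j}{2\pi}L_j-C\qquad\text{for a.e. }x\in\{f_j>0\}.
\]
As $L_j$ is large, such a point $x$ lies in $B_r(X_i)$ for some $i$ with $\sigma_i=1$, and
\[
\max\{|x-X_i|,\ep_i\}^{\gamma_i}\le C\ep_j^{\gamma_j}.
\]
If $j\prec i$, then (H1) gives $\ep_i^{\gamma_i}\le C\delta\ep_i^{\gamma_i}$, which is impossible once $\delta<1/C$. Since the circulations are distinct, either $i=j$ or $i\prec j$. This proves \eqref{supp}.

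\smallskip
\noindent{\bf Step 2.} Write $f_j=g_j+e_j$ with $g_j=f_j\mathbf 1_{B_r(X_j)}$. By \eqref{supp},
\begin{equation}\label{halo}
\int e_j\,dx\le C\sum_{i\prec j}\ep_j^{2\gamma_j/\gamma_i-2}\le C\ep_j^{c}.
\end{equation}
In particular $J_j(f_j,X_j)\le C$. Lemma \ref{pot} with $a=\ep_j^2$ shows that $Ne_j$ and $\cG e_j$ are $o(1)$ uniformly in $D$. Therefore $E(u)=E(\sum\sigma_jg_j)+o(1)$ and $P(f_j)=P(g_j)+o(1)$. Each $g_j$ is supported in $B_{C\ep_j}(X_j)$ and has mass $\gamma_j+o(1)$. We conclude that
\[
E(u)=\sum_jP(g_j)-W(X)+o(1)=\sum_jP(\rho_j)-\sum_j\cD(f_j)-W(X)+o(1).
\]
Comparison with \eqref{test} and \eqref{gain} gives
\begin{equation}\label{small}
W(X)-w_0+\sum_j\cD(f_j)\le o(1).
\end{equation}

\noindent{\bf Step 3.} By \eqref{small}, $X$ stays at a fixed positive distance from $\partial\cO$, and $\cD(f_j)\le1$. So there are points $Z_j$ with $J_j(f_j,Z_j)\le C_*$. Lemma \ref{stream}(i) gives $|Z-X|\le C/L$, and hence $Z\in\cO$. By the definition of $A_0$ we get $\lambda(u)\le A_0$. Thus $u=\zeta$, and assertion (iv) follows from \eqref{supp}--\eqref{small}.
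\end{proof}

\subsection{Steadiness and stability}

\begin{proof}[Proof of Theorem \ref{steady}]
It remains to prove (i)--(iii). Let $\zeta\in\cM$ and $\psi=\cG\zeta$. We know that $\zeta=F\circ\tau$ and $\psi=\psi^\Delta\circ\tau$. Since $\psi\in W^{2,2}(D)$, we have $\zeta=-\Delta\psi=0$ a.e.\ on each level set of $\psi$. So $F$ vanishes a.e.\ on each interval where $\psi^\Delta$ is constant. It follows that $\zeta=\phi(\psi)$ a.e.\ for a bounded nondecreasing $\phi$. If $\Phi$ is a primitive of $\phi$, then $\zeta\nabla^\perp\psi=\nabla^\perp\Phi(\psi)$ is divergence free. This proves (ii).

Let $v_n\in\cK\cap\cR$ with $E(v_n)\to M$. A subsequence converges weakly in $L^2$ to an element of $\cM\subset\cR$. All elements of $\cR$ have the same $L^2$ and $L^\infty$ norms, so the convergence is strong in $L^2$, and then in $L^p$. In particular $\cM$ is compact. The functional $\lambda$ is Lipschitz on $L^p(D)$ and is at most $A_0$ on $\cM$. Hence $\cK$ contains all $v\in\cR$ within some positive distance of $\cM$. This proves (i) and \eqref{barrier}. Assertion (iii) follows from Lemma \ref{burton}.
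\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For large $n$ the ball of radius $1/n$ around $\bar X$ is a well. It remains a well for some distinct circulations $\kappa_i^n$ with $|\kappa^n_i-\kappa_i|<1/n$. Apply Theorem \ref{steady} to circular patches of radii $\ep_i=\epsilon_n^{1/(\kappa_i^n)^2}$, with $\epsilon_n$ small enough.
\end{proof}

\subsection{Stability of a single flow}

\begin{proof}[Proof of Theorem \ref{single}]
The function $\psi=\cG\zeta$ is positive in $D$ and harmonic near $\partial D$. By Hopf's lemma, $D_s$ is a small smooth perturbation of $D$ that contains the support of $\zeta$. Let $\cG_s$ and $E_s$ be its Green operator and energy. Then $\cG_s\zeta=\psi-s$, so $\zeta$ is steady in $D_s$.

Let $u\in\cR$ vanish outside $D_s$. The function $\cG_s(u-\zeta)$ is the orthogonal projection of $\cG(u-\zeta)$ onto $H_0^1(D_s)\subset H^1_0(D)$. Using \eqref{quad} in both domains and $\int(u-\zeta)\,dx=0$, we get
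\begin{equation}\label{shrink}
E_s(u)-E_s(\zeta)=E(u)-M-\frac12\int_D|\nabla(\cG-\cG_s)(u-\zeta)|^2\,dx .
\end{equation}
Suppose that \eqref{barrier} fails for $\{\zeta\}$ in $D_s$, for some small $\alpha$. By \eqref{shrink} and the compactness of maximizing sequences proved above, there is $u\in\cM$ with $\|u-\zeta\|_p=\alpha$ for which the integral in \eqref{shrink} vanishes. Then $\psi':=\cG u$ equals $\psi$ in $D\setminus D_s$. We show that this forces $u=\zeta$. The contradiction and Lemma \ref{burton} then complete the proof.

Let $0=a_0<a_1<\dots<a_n$ be the values of $\zeta$. By Theorem \ref{steady}(ii) there are $\mu_l,\mu_l'>0$ such that, up to null sets,
\[
\{\zeta\ge a_l\}=\{\psi>\mu_l\},\qquad\{u\ge a_l\}=\{\psi'>\mu'_l\},\qquad l=1,\dots,n.
\]
We prove by induction on $l$ that these two sets agree a.e. Assume this for all smaller indices. By symmetry we may suppose $\mu:=\mu_l\le\mu_l'$.

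On $O=\{\psi<\mu\}\cap\{\psi'<\mu\}$ we have $u=\zeta$ a.e., so $\psi-\psi'$ is harmonic there. It therefore vanishes on the component $O_0$ of $O$ that contains a collar of $\partial D$. Consequently $O_0$ is open and relatively closed in each of the sets $\{\psi<\mu\}$ and $\{\psi'<\mu\}$. These sets are connected, because $\psi,\psi'$ are superharmonic and so each component reaches the collar. Hence both sets equal $O_0$.

Let $V$ be a component of $\{\psi'>\mu\}$. Then $\psi\ge\mu$ in $V$, so either $\psi>\mu$ or $\psi\equiv\mu$ in $V$. In the second case, take a disc in $V$ that touches $\partial V$ at a point $x_0$. Hopf's lemma gives $\nabla\psi'(x_0)\ne0$, so $x_0\in\overline{O_0}$. As both functions are $C^1$, we get $\nabla\psi(x_0)=\nabla\psi'(x_0)\neq0$, which contradicts $\psi\equiv\mu$ in $V$. Thus $\{\psi'>\mu_l'\}\subset\{\psi>\mu_l\}$. These sets have the same measure, and the induction is complete.
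\end{proof}

\section{Proof of Theorem \ref{nec}}

Put $\zeta=v_f$ and $\psi=\cG\zeta$. By Lemma \ref{stream},
\begin{equation}\label{close}
\|\psi-\Psi_X\|_\infty\le C .
\end{equation}
Fix $i\ne j$ with $\sigma_i=\sigma_j$. Replacing $\zeta$ by $-\zeta$ if necessary, we assume that both vortices are positive. We order them so that either $\gamma_i<\gamma_j$, or $\gamma_i=\gamma_j$ and $\ep_i\ge\ep_j$. Write $B=B_r(X_i)$ and $B'=B_r(X_j)$.

\subsection{The first variation}
For each $\ell>0$ there is a number $s(\ell)$ such that, up to a null set,
\begin{equation}\label{level}
U_\ell:=\{\zeta>\ell\}=\{\psi>s(\ell)\}.
\end{equation}
To see this, suppose that for some $s$ both $\{\zeta>\ell,\ \psi<s\}$ and $\{\zeta\le\ell,\ \psi>s\}$ have positive measure. Exchange the values of $\zeta$ between subsets of these two sets of equal small measure. This gives rearrangements $u$ arbitrarily close to $\zeta$ with
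\[
\int(u-\zeta)\psi\,dx=\int(u-\zeta)(\psi-s)\,dx>0,
\]
which contradicts local maximality by \eqref{quad}. Hence $\{\psi>s\}\subset U_\ell\subset\{\psi\ge s\}$ for some $s$. Since $\zeta=0$ a.e.\ on $\{\psi=s\}$, \eqref{level} follows.

Put $\ell_i=\gamma_i/(2K\ep_i^2)$. By \eqref{system}, the mass of $f_i$ on $\{f_i\le\ell_i\}$ is at most $\gamma_i/2$. Its mass outside $B$ is at most $\gamma_i/4$. Since $f_i\le K\ep_i^{-2}$,
\begin{equation}\label{area}
|U_{\ell_i}\cap B|\ge c\ep_i^2 .
\end{equation}
In particular $s(\ell_i)\le\sup_B\psi\le\frac{\gamma_i}{2\pi}L_i+C$. Now apply \eqref{close} near $X_j$. There is $c_1\in(0,1)$ such that, with $R=c_1\ep_i^{\gamma_i/\gamma_j}$,
\begin{equation}\label{fill}
\ep_j\le R\quad\Longrightarrow\quad B_R(X_j)\subset U_{\ell_i}.
\end{equation}
If $\gamma_i<\gamma_j$, this inclusion would give $\|\zeta\|_1\ge\pi R^2\ell_i\ge c\ep_i^{2\gamma_i/\gamma_j-2}$, which is impossible for small $|\ep|$. Thus $\ep_j>R$, and so $\ep_i^{\gamma_i}\le C\ep_j^{\gamma_j}$.

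\subsection{The second variation}
It remains to exclude $\gamma_i=\gamma_j$. In this case
\begin{equation}\label{both}
\min\{|U_\ell\cap B|,\,|U_\ell\cap B'|\}\ge c\ep_i^2\qquad\text{for }0<\ell\le\ell_i .
\end{equation}
For $B$ this is \eqref{area}. For $B'$ it follows from \eqref{fill} if $\ep_j\le c_1\ep_i$, and otherwise from \eqref{area} for the index $j$, since $\ell_j\ge\ell_i$.

We have $|U_\ell|\le kK|\ep|^2$, so $U_\ell$ cannot contain the disc with center $X_i$ and radius $\sqrt{kK}|\ep|$. By \eqref{close}, for all $\ell>0$,
\begin{equation}\label{high}
s(\ell)\ge\frac{\gamma_i}{2\pi}L-C,\qquad\{\psi>s(\ell)-2\}\cap(B\cup B')\subset B_\varrho(X_i)\cup B_\varrho(X_j),
\end{equation}
where $\varrho=C|\ep|$. The same argument for $-\zeta$ shows that $\psi<0$ a.e.\ on $\{\zeta<0\}$.

We need a lower bound for the area between two level sets. Let $\Omega$ be $B$ or $B'$, let $0<t<1$ and $a\ge s(\ell)-1$. The function $w=\min\{(\psi-a)^+,t\}$ belongs to $H_0^1(\Omega)$ by \eqref{high}, and $\int_\Omega|\nabla w|^2dx=\int_\Omega\zeta w\,dx\le Ct$. The Sobolev inequality $\|w\|_{L^2(\Omega)}\le C\|\nabla w\|_{L^1(\Omega)}$ and the Cauchy--Schwarz inequality give
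\begin{equation}\label{iso}
|\{a<\psi\le a+t\}\cap\Omega|\ge ct\,|\{\psi>a+t\}\cap\Omega| .
\end{equation}

Put $\psi_t=\psi+2t\mathbf 1_B$. Let $z_t$ be a rearrangement of $\zeta^+$ ordered along $\psi_t$, and let $U_\ell^t=\{z_t>\ell\}$. Then $|U^t_\ell|=|U_\ell|$. Up to null sets, $U^t_\ell$ contains or is contained in each superlevel set of $\psi_t$. Writing $s=s(\ell)$ and comparing measures, we find
\[
\{\psi>s+2t\}\subset\{\psi_t>s+2t\}\subset U_\ell^t\subset\{\psi_t>s\}\subset\{\psi>s-2t\}.
\]
Thus $z_t$ vanishes where $\psi\le0$, and $u_t=z_t-\zeta^-$ is a rearrangement of $\zeta$. Also $|U_\ell\setminus U^t_\ell|\to0$ as $t\to0$ for every $\ell$. Hence $u_t\to\zeta$ in $L^1$, and therefore in $L^p$.

The circulation moved into $B$ is
\[
q:=\int_B(u_t-\zeta)\,dx=\int_0^\infty q_\ell\,d\ell,\qquad q_\ell=|U^t_\ell\cap B|-|U_\ell\cap B|=|U_\ell\setminus B|-|U_\ell^t\setminus B| .
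\]
If $U^t_\ell\supset\{\psi_t>s+t\}$, then $q_\ell\ge|\{s-t<\psi\le s\}\cap B|$. If $U^t_\ell\subset\{\psi_t>s+t\}$, then $q_\ell\ge|\{s<\psi\le s+t\}\cap B'|$. In both cases $q_\ell\ge0$. By \eqref{both} and \eqref{iso}, $\liminf_{t\to0}q_\ell/t\ge c\ep_i^2$ for $\ell\le\ell_i$. Fatou's lemma now gives $q\ge c_2t$ for small $t$, with $c_2>0$ independent of $\ep$.

By Lemma \ref{ryff}, $\int(u_t-\zeta)\psi_t\,dx\ge0$, that is, $\int(u_t-\zeta)\psi\,dx\ge-2tq$. To estimate the quadratic term in \eqref{quad}, use
\[
\varphi(x)=\min\Big\{1,\frac{\ln^+(r/|x-X_i|)}{\ln(r/\varrho)}\Big\}\in H^1_0(B).
\]
By \eqref{high}, $u_t-\zeta$ vanishes in $B\setminus B_\varrho(X_i)$. Therefore
\[
q^2=\Big(\int(u_t-\zeta)\varphi\,dx\Big)^2\le2E(u_t-\zeta)\|\nabla\varphi\|_2^2\le\frac CL\,E(u_t-\zeta).
\]
It follows that
\[
E(u_t)-E(\zeta)\ge q(cLq-2t)\ge qt(cc_2L-2)>0
\]
if $L$ is large and $t$ is small. This contradicts local maximality and proves Theorem \ref{nec}. \qed

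\section{Proofs of Theorems \ref{dyn} and \ref{sphere}}

In this section the circulations are distinct and (H2) holds. Decreasing $\theta$ preserves (H2), so we may assume that
\begin{equation}\label{order}
\gamma_iL_i\ge(1+\theta)\gamma_jL_j\quad\text{and}\quad(1+\theta)^2\gamma_i\le\gamma_j\qquad\text{whenever }i\prec j .
\end{equation}
Define $c_0>0$ by $3c_0=\frac{\theta}{2\pi(1+\theta)}\min_i\gamma_i$.

\subsection{The cost of exchanging vorticity}
Let $f$ be an $\ep$-system and $X\in\Sigma$. We assume that
\begin{equation}\label{home}
\int_{D\setminus B_r(X_i)}f_i\,dx\le m_*\qquad\text{for all }i,
\end{equation}
where the constant $m_*\le\min\{c_0,\gamma_1/2,\dots,\gamma_k/2\}$ is fixed in the next lemma. We split each blob into the part near $X_i$ and the part that has escaped:
\[
g_i=f_i\mathbf 1_{B_{2r}(X_i)},\qquad e_i=f_i-g_i,\qquad m_i=\int e_i\,dx\le m_* .
\]
Put $v_g=\sum\sigma_ig_i$ and $v_e=\sum\sigma_ie_i$. The key estimate says that the escaped fluid, wherever it is, returns strictly less than the energy $\frac{\gamma_i}{2\pi}m_iL_i$ needed to remove it, up to a negligible error.

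\begin{lemma}\label{exchange}
If $m_*$ and $|\ep|$ are small enough, then \eqref{home} implies
\[
E(v_f)\le E(v_g)+\sum_i\Big(\frac{\gamma_i}{2\pi}-2c_0\Big)m_iL_i+C|\ep|^{2\theta}.
\]
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $m_*$. Since $G\ge0$ and $E$ is a positive quadratic form,
\[
E(v_f)-E(v_g)=E(v_e)+\int v_e\,\cG v_g\,dx\le k\sum_iE(e_i)+\sum_{i,j:\ \sigma_i=\sigma_j}\int e_i\,\cG g_j\,dx .
\]
Lemma \ref{pot} with $a=\ep_i$ gives $E(e_i)\le Cm_i(m_*L_i+1)$. The term $\int e_i\cG g_i\,dx$ obeys the same bound. Indeed, the part of $g_i$ in $B_r(X_i)$ is at distance at least $r$ from the support of $e_i$, and the rest of $g_i$ has mass at most $m_*$.

Now let $j\ne i$ and $\sigma_j=\sigma_i$. Put $e_{ij}=e_i\mathbf 1_{B_{4r}(X_j)}$ and $m_{ij}=\int e_{ij}\,dx$. Then
\[
\int(e_i-e_{ij})\cG g_j\,dx\le Cm_i,\qquad\sum_{j\neq i}m_{ij}\le m_i .
\]
If $i\prec j$, we apply Lemma \ref{pot} to $g_j$ with $a=\ep_j$. By the first inequality in \eqref{order},
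\[
\int e_{ij}\,\cG g_j\,dx\le m_{ij}\Big(\frac{\gamma_jL_j}{2\pi}+C\Big)\le\frac{\gamma_im_{ij}L_i}{2\pi(1+\theta)}+Cm_i .
\]
If $j\prec i$, we apply Lemma \ref{pot} to $e_{ij}$ instead, with $a=\ep_i^{1+\theta}$. By the symmetry of $G$ and the second inequality in \eqref{order},
\[
\int e_{ij}\,\cG g_j\,dx\le\gamma_j\Big(\frac{(1+\theta)m_{ij}L_i}{2\pi}+Cm_i+C\ep_i^{2\theta}\Big)\le\frac{\gamma_im_{ij}L_i}{2\pi(1+\theta)}+Cm_i+C\ep_i^{2\theta}.
\]
Adding these estimates gives
\[
E(v_f)-E(v_g)\le\sum_i\Big(\frac{\gamma_i}{2\pi}-3c_0+Cm_*+\frac CL\Big)m_iL_i+C|\ep|^{2\theta}.
\]
It suffices to take $Cm_*+C/L\le c_0$.
\end{proof}

\begin{proposition}\label{coercive}
There is $c\in(0,1]$ with the following property. Suppose that \eqref{home} holds and that
\[
\Lambda(f):=\sum_iP(f_i^*)-E(v_f)\le A .
\]
Then there are points $Z_i\in B_{2r}(X_i)$ such that
\[
J_i(f_i,Z_i)\le C_A,\qquad W(Z)+c\sum_i\cD(f_i)\le\Lambda(f)+\frac{C_A}L,
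\]
where $C_A$ depends only on $A$ and the fixed data.
\end{proposition}

\begin{proof}
We have $E(v_g)=\sum_iP(g_i)-Q$, where
\[
Q=\frac12\sum_i\iint h(x,y)g_i(x)g_i(y)\,dxdy-\sum_{i<j}\sigma_i\sigma_j\iint G(x,y)g_i(x)g_j(y)\,dxdy .
\]
The kernels in $Q$ are uniformly bounded and Lipschitz on the relevant products of discs $B_{2r}(X_i)$. In particular $|Q|\le C$.

Next, $g_i^*\le f_i^*$, and $\ln\frac1{|x-y|}\ge L_i-C$ for $x,y$ in the support of $f_i^*$. Since $m_i\le c_0$,
\[
P(f_i^*)-P(g_i^*)\ge\frac{\gamma_i^2-(\gamma_i-m_i)^2}{4\pi}(L_i-C)\ge\Big(\frac{\gamma_i}{2\pi}-c_0\Big)m_iL_i .
\]
Together with Lemma \ref{exchange}, this gives
\begin{equation}\label{main}
Q+\sum_i\big(\cD(g_i)+c_0m_iL_i\big)\le\Lambda(f)+C|\ep|^{2\theta}.
\end{equation}
Thus $\cD(g_i)+m_iL_i\le C_A$. By Lemma \ref{conc} there is $Z_i\in B_{2r}(X_i)$ with $J_i(g_i,Z_i)\le C_A$. Since $J_i(e_i,Z_i)\le Cm_iL_i$, we get $J_i(f_i,Z_i)\le C_A$. Lemma \ref{stream}(i) and the bound $m_i\le C_A/L$ now yield $|Q-W(Z)|\le C_A/L$.

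Finally, Lemma \ref{pot} gives
\[
P(f_i^*)-P(g_i^*)=\frac12\int(f_i^*-g_i^*)N(f_i^*+g_i^*)\,dx\le Cm_iL_i
\]
and $P(f_i)-P(g_i)=\frac12\int e_iN(f_i+g_i)\,dx\ge-Cm_i$. Hence $\cD(f_i)\le\cD(g_i)+Cm_iL_i$, and the proposition follows from \eqref{main}.
\end{proof}

\subsection{Bounded domains}

\begin{proof}[Proof of Theorem \ref{dyn}]
For each $t$, $f(t)$ is an $\ep$-system and $f_i(t)^*=(f_i^0)^*$. The support condition gives $\Lambda(f^0)=\Theta+O(|\ep|)$. By Lemma \ref{burton}(i),
\[
\Lambda(f(t))\le\Theta+C\beta\le w_\partial\qquad\text{for all }t,
\]
provided that $\bar\ep$ and $\bar b$ are small. Apply Proposition \ref{coercive} with $A=|w_\partial|$. It yields a constant $C_1$ such that, whenever $f(t)$ satisfies \eqref{home} for some $X\in\overline\cO$, there is $Z$ with
\begin{equation}\label{good}
J_i(f_i(t),Z_i)\le C_1\ \text{ for all }i,\qquad W(Z)+c\sum_i\cD(f_i(t))\le\Theta+C_1\beta .
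\end{equation}
We may assume $C_1\beta\le\eta/2$.

Let $S$ be the set of times at which \eqref{good} holds for some $Z\in\overline\cO$. It contains $0$, with $Z=X^0$, and it is closed by compactness. Let $t_1\in S$, with corresponding point $X$. Then $X$ belongs to $\{W\le w_\partial-\eta/2\}\cap\overline\cO$, which is a compact subset of $\cO$ independent of $\ep$. For $t$ near $t_1$ we have $J_i(f_i(t),X_i)\le C_1+1$. This implies \eqref{home} when $|\ep|$ is small, so \eqref{good} holds for some $Z$. By Lemma \ref{stream}(i), $|Z-X|\le C/L$, and hence $Z\in\cO$. Thus $S$ is open, and $S=\R$. This proves (i) and (ii).

For (iii) we use the standard symmetrization of the weak formulation. For $\varphi\in C_c^\infty(D)$,
\[
\int\omega\,\nabla^\perp\cG\omega\cdot\nabla\varphi\,dx=\iint T_\varphi(x,y)\,\omega(x)\omega(y)\,dxdy,
\]
where $T_\varphi(x,y)=\frac12\big(\nabla\varphi(x)\cdot\nabla_x^\perp G(x,y)+\nabla\varphi(y)\cdot\nabla_y^\perp G(x,y)\big)$ is bounded. Since $W(X(t_0))<w_\partial$, the solution $Y$ stays in $\cO$. Choose $\chi\in C_c^\infty(B_{2r}(0);\R^2)$ with $\chi(x)=x$ on $B_r(0)$, and put
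\[
q_i(t)=\int\chi(x-Y_i(t))\,\omega(t,x)\,dx .
\]
Consider a time at which $|X-Y|\le r/2$, and let $\varphi$ be a component of $\chi(\cdot-Y_i)$. Then $\nabla\varphi$ is constant on each $B_{r/2}(X_l)$, so the singular part of $T_\varphi$ cancels near $(X_l,X_l)$. Consequently
\[
|T_\varphi(x,y)-T_\varphi(X_l,X_n)|\le C(|x-X_l|+|y-X_n|)\qquad\text{for all }l,n .
\]
Moreover $\sum_{l,n}\kappa_l\kappa_nT_\varphi(X_l,X_n)=-\nabla\varphi(X_i)\cdot\nabla_i^\perp W(X)$. By Lemma \ref{stream}(i) and $\|\omega-v_f\|_1\le C\beta$, we obtain
\[
q_i=\kappa_i(X_i-Y_i)+O(\beta),\qquad\dot q_i=-\kappa_i\dot Y_i-\nabla_i^\perp W(X)+O(\beta).
\]
With \eqref{pv} this gives $|\dot q|\le C(|q|+\beta)$.

Let $\hat X_i(t)$ be the center of mass of $f_i(t)$. It is continuous in $t$, and $|\hat X-X|\le C/L$. Gronwall's inequality gives (iii) on the maximal interval around $t_0$ where $|\hat X-Y|\le r/4$. At a finite endpoint of this interval the right-hand side of (iii) is at least $r/8$. Since $D$ is bounded, (iii) holds beyond that endpoint after enlarging $C$.
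\end{proof}

\subsection{The sphere}

\begin{proof}[Proof of Theorem \ref{sphere}]
Smooth solutions on $\mathbb S^2$ are global and conserve the kinetic energy and the moment $\int x\,\omega$; see \cite{Ta}. We take $G(x,y)=\frac1{2\pi}\ln\frac2{|x-y|}$, which is a nonnegative and positive definite kernel. Since $\cG1$ is constant, $E(v_{f(t)})$ differs from the kinetic energy by a constant. Therefore
\begin{equation}\label{slow}
E(v_{f(t)})=E(v_{f^0})\ge\sum_i\frac{\gamma_i^2}{4\pi}L_i-C .
\end{equation}
By compactness there is $\alpha>0$ such that all points of
\[
\Sigma=\Big\{X\in(\mathbb S^2)^k\ \Big|\ \big|\textstyle\sum_i\kappa_i(X_i-X_i^0)\big|\le\alpha\Big\}
\]
have distinct components. Choose $r$ as before. A ball of radius $a\le2$ on $\mathbb S^2$ has area exactly $\pi a^2$. Hence Lemma \ref{pot}, inequality \eqref{conc1}, Lemma \ref{stream}(i) and Lemma \ref{exchange} hold with the same proofs. None of them uses symmetric rearrangement.

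Suppose that $f(t)$ satisfies \eqref{home} for some $X\in\Sigma$. Then $E(v_g)\le\sum P(g_i)+C$, and \eqref{conc1} gives points $Z_i$ with
\[
P(g_i)\le\frac{\gamma_i^2}{4\pi}L_i-\Big(\frac{\gamma_i}{2\pi}-c_0\Big)m_iL_i-\frac{\gamma_i}{8\pi}J_i(g_i,Z_i)+C .
\]
By Lemma \ref{exchange} and \eqref{slow}, $J_i(g_i,Z_i)+m_iL_i\le C$. Hence $J_i(f_i(t),Z_i)\le C_1$ for a fixed constant $C_1$. Conservation of the moment and Lemma \ref{stream}(i) give $|\sum\kappa_i(Z_i-X_i^0)|\le C/L$, so $Z\in\Sigma$. As in the previous proof, the set of times at which $J_i(f_i(t),Z_i)\le C_1$ holds for all $i$ and some $Z\in\Sigma$ is nonempty, closed and open. This proves the first assertion. The statement for $k=2$ follows from the identity
\[
|\kappa_1X_1+\kappa_2X_2|^2=(\kappa_1+\kappa_2)^2-\kappa_1\kappa_2|X_1-X_2|^2 .\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{wells}}

(i) Let $D_0$ be a union of $k$ unit discs with disjoint closures and collinear centers $z_1,\dots,z_k$. Join consecutive discs by thin channels to obtain a smooth simply-connected domain $D$. For $y$ in a compact subset of $D_0$, the function $G_D(\cdot,y)-G_{D_0}(\cdot,y)$ is harmonic in each disc. Its boundary values are uniformly bounded and vanish away from the mouths of the channels. As the mouths shrink, it therefore tends to zero locally uniformly. Hence
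\[
W(X)\longrightarrow\sum_i\frac{\kappa_i^2}{4\pi}\ln\frac1{1-|X_i-z_i|^2}
\]
locally uniformly on $\prod_iB_1(z_i)$. Take $\cO=\prod_iB_{1-\alpha}(z_i)$, first with $\alpha$ small and then with thin enough channels.

(ii) Let $S=\R\times(-1,1)$ and write $X_i=(a_i,b_i)$. The explicit Green function of the strip gives
\[
H_S(X_i)=-\frac1{2\pi}\ln\Big(\frac4\pi\cos\frac{\pi b_i}2\Big),\qquad c\le e^{\pi|a_i-a_j|/2}\,G_S(X_i,X_j)\le C,
\]
where the second estimate holds for $|b_i|,|b_j|\le\frac12$ and $|a_i-a_j|\ge1$. Put $w_S=\frac12H_S(0)\sum\kappa_i^2$ and
\[
\cO=\big\{X\in D^k\ \big|\ a_{i+1}-a_i>d,\ \ |b_i|<\tfrac12,\ \ \dist(X_i,\partial D)>\alpha\big\}.
\]
Fix $d$ large. The interactions of neighbors contribute positively to $W_S$ and dominate all the other interactions. Thus on $\overline\cO$,
\[
W_S(X)\ge\frac12\sum_i\kappa_i^2H_S(X_i)+c\sum_{i<k}e^{-\pi(a_{i+1}-a_i)/2}.
\]
By Dirichlet's principle, $G_S-G_D$ is a positive semidefinite kernel on $D$, so $W_D\ge W_S$. Hence there is $c_3\in(0,1)$, independent of $D$ and $\alpha$, such that $W_D\ge w_S+c_3$ at the points of $\overline\cO$ where some $a_{i+1}-a_i=d$ or some $|b_i|=\frac12$.

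If $\dist(X_i,\partial D)=\alpha$, comparison with a supporting half-plane gives $H_D(X_i)\ge\frac1{2\pi}\ln\frac1{2\alpha}$. Since $H_D\ge H_S$ and $0\le G_D\le G_S$, we can fix $\alpha\in(0,\frac12)$, independent of $D$, so that $W_D\ge w_S+1$ at such points of $\overline\cO$. Therefore $W_D\ge w_S+c_3$ on $\partial\cO$.

Finally, fix $X$ with all $b_i=0$ and with gaps larger than $d$, so large that $W_S(X)<w_S+c_3/2$. As $\ell\to\infty$, the domains $D$ exhaust $S$, so $W_D(X)\to W_S(X)$. For large $\ell$ we thus have $X\in\cO$ and $W_D(X)<w_S+c_3$. Hence $\cO$ is a well. \qed

\begin{thebibliography}{99}

\bibitem{AJY} K. Abe, I.-J. Jeong and Y. Yao, Stability for multiple Lamb dipoles, preprint, 2025.

\bibitem{B87} G. R. Burton, Rearrangements of functions, maximization of convex functionals, and vortex rings, \emph{Math. Ann.} 276 (1987), 225--253.

\bibitem{B05} G. R. Burton, Global nonlinear stability for steady ideal fluid flow in bounded planar domains, \emph{Arch. Ration. Mech. Anal.} 176 (2005), 149--163.

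\bibitem{BM} P. Butt\`a and C. Marchioro, Long time evolution of concentrated Euler flows with planar symmetry, \emph{SIAM J. Math. Anal.} 50 (2018), 735--760.

\bibitem{CLW} D. Cao, S. Li and G. Wang, Desingularization of vortices for the incompressible Euler equation on a sphere, arXiv:2411.07645.

\bibitem{CPY} D. Cao, S. Peng and S. Yan, Planar vortex patch problem in incompressible steady flow, \emph{Adv. Math.} 270 (2015), 263--301.

\bibitem{CW19} D. Cao and G. Wang, Steady double vortex patches with opposite signs in a planar ideal fluid, arXiv:1709.07115.

\bibitem{CW21} D. Cao and G. Wang, Nonlinear stability of planar vortex patches in an ideal fluid, \emph{J. Math. Fluid Mech.} 23 (2021).

\bibitem{CW26} D. Cao and G. Wang, Global persistence of nearly radial concentrated vortices in a bounded domain, arXiv:2609.00645.

\bibitem{CJY} K. Choi, I.-J. Jeong and Y. Yao, Stability of vortex quadrupoles with odd-odd symmetry, preprint, 2024.

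\bibitem{DPMP} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, Global in time vortex configurations for the 2D Euler equations, arXiv:2310.07238.

\bibitem{EM} A. R. Elcrat and K. G. Miller, Rearrangements in steady multiple vortex flows, \emph{Comm. Partial Differential Equations} 20 (1995), 1481--1490.

\bibitem{GT} M. Grossi and F. Takahashi, Nonexistence of multi-bubble solutions to some elliptic equations on convex domains, \emph{J. Funct. Anal.} 259 (2010), 904--917.

\bibitem{HHM} Z. Hassainia, T. Hmidi and N. Masmoudi, Rigorous derivation of the leapfrogging motion for planar Euler equations, \emph{Invent. Math.} (2025).

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{LWZ} Y. Long, Y. Wang and C. Zeng, Concentrated steady vorticities of the Euler equation on 2-d domains and their linear stability, \emph{J. Differential Equations} 266 (2019), 6661--6701.

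\bibitem{MP} C. Marchioro and M. Pulvirenti, Vortices and localization in Euler flows, \emph{Comm. Math. Phys.} 154 (1993), 49--61.

\bibitem{M} D. Meyer, Long time confinement of multiple concentrated vortices, arXiv:2506.01477.

\bibitem{R} J. V. Ryff, Measure preserving transformations and rearrangements, \emph{J. Math. Anal. Appl.} 31 (1970), 449--458.

\bibitem{SV} D. Smets and J. Van Schaftingen, Desingularization of vortices for the Euler equation, \emph{Arch. Ration. Mech. Anal.} 198 (2010), 869--925.

\bibitem{Ta} M. Taylor, Euler equation on a rotating surface, \emph{J. Funct. Anal.} 270 (2016), 3884--3945.

\bibitem{T83} B. Turkington, On steady vortex flow in two dimensions, I, II, \emph{Comm. Partial Differential Equations} 8 (1983), 999--1030, 1031--1071.

\bibitem{T87} B. Turkington, On the evolution of a concentrated vortex in an ideal fluid, \emph{Arch. Ration. Mech. Anal.} 97 (1987), 75--87.

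\bibitem{W} G. Wang, Stability of two-dimensional steady Euler flows with concentrated vorticity, \emph{Math. Ann.} 389 (2024); arXiv:2111.09476.

\bibitem{WZ} G. Wang and B. Zuo, Stable plane Euler flows with concentrated and sign-changing vorticity, arXiv:2301.07239.

\bibitem{Y} V. I. Yudovich, Non-stationary flow of an ideal incompressible liquid, \emph{USSR Comput. Math. Math. Phys.} 3 (1963), 1407--1456.

\bibitem{Z} S. Zbarsky, From point vortices to vortex patches in self-similar expanding configurations, \emph{Comm. Math. Phys.} 388 (2021), 707--733.

\end{thebibliography}

\end{document}
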